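\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{cornn}{Corollary}
\numberwithin{equation}{section}

\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\BB{\mathbb B}
\newcommand\pl{\mathfrak X}
\newcommand\mm{\mathfrak m}
\newcommand\htop{h_{\mathrm{top}}}
\newcommand\halg{h_{\mathrm{alg}}}
\newcommand\hbir{h_{\mathrm{bir}}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Escape of mass and Friedland's conjecture]{Escape of mass and Friedland's entropy conjecture for rational maps}
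\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a dominant rational self-map of a complex projective manifold. Friedland conjectured that on a suitable birational model the topological entropy of $f$ equals its algebraic entropy. We disprove this by bounding the entropy carried by escaping mass. We find birational maps with positive algebraic entropy whose topological entropy vanishes on every model. The conjecture also fails for a rational map of the plane and for a Cremona transformation of three-space, both defined over $\Q$. In the planar example exactly half of the entropy is lost, and we show that no skew product over a M\"obius transformation loses more.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $k$ with a K\"ahler form $\omega$, and let
\[
 f\colon X\dashrightarrow X
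\]
be a dominant rational map. Its dynamical degrees and its algebraic entropy are
\[
 d_p(f)=\lim_{n\to\infty}\Big(\int_X (f^n)^*\omega^p\wedge\omega^{k-p}\Big)^{1/n},
 \qquad \halg(f)=\max_{0\le p\le k}\log d_p(f).
\]
The topological entropy $\htop(f)$ is defined by counting $(n,\eps)$-separated orbits among those which avoid the indeterminacy set. Equivalently, it is the entropy of the shift on the closure of the set of these orbits in $X^{\N}$.

If $f$ is holomorphic, then $\htop(f)=\halg(f)$ by the theorems of Gromov \cite{Gromov} and Yomdin \cite{Yomdin}. For rational maps, Dinh and Sibony \cite{DS} proved that $\halg$ is invariant under birational conjugation and that
\begin{equation}\label{DSbound}
 \htop(f)\le\halg(f).
\end{equation}
Equality was expected in \cite{Friedland91}, but Guedj \cite{Guedj} observed that $\htop$ depends on the model. The map $(w,x)\mapsto(w+1,x^2)$ has entropy $0$ on $\PP^2$ and entropy $\log 2$ on $\PP^1\times\PP^1$. Friedland \cite{Friedland07} then conjectured that a poor choice of model is the only obstacle: \emph{every dominant rational map is birationally conjugate to one for which equality holds in \eqref{DSbound}}. The same question is raised in Dinh's ICM address \cite{Dinh}.

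In this article we show that the answer is negative. By a \emph{model} we mean a projective variety $Y$ together with a birational map to $X$. We write $f_Y$ for the induced self-map of $Y$ and set
\[
 \hbir(f):=\sup_Y\htop(f_Y)\le\halg(f).
\]
Our main result says that all of the entropy can be missing, on all models at once. Let $\lambda=1.722\ldots$ be the largest root of $T^4-T^3-T^2-T+1$.

\begin{thmA}
For every $k\ge5$ there is a birational self-map $f$ of a projective manifold of dimension $k$ such that
\[
 \halg(f)=\log\lambda>0\qquad\text{and}\qquad\hbir(f)=0.
\]
For $k\ge6$ there is such a map defined over a number field.
\end{thmA}

The maps are explicit. Let $E=\CC/(\Z+i\Z)$ and $c=\wp/\wp(\frac12)$, where $\wp$ is the Weierstrass function. In dimension five we take the self-map
\begin{equation}\label{falpha}
 f_\alpha(b,x_1,x_2,x_3,x_4)=\Big(b+\alpha,\ x_2,\ x_3,\ x_4,\ c(b)\,\frac{x_2x_3x_4}{x_1}\Big)
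\end{equation}
of $E\times(\PP^1)^4$. Any $\alpha\in\R^2/\Z^2$ which is not singular in the sense of Khintchine will do. The excluded parameters form a set of Hausdorff dimension $\frac43$ by \cite{Cheung}, so the conjecture fails for almost every member of an algebraic family. The same family shows that it cannot be repaired by substituting another algebraic invariant for $\halg$.

\begin{cornn}
There are $\alpha,\alpha'\in E$ such that a field automorphism of $\CC$ carries $f_\alpha$ to $f_{\alpha'}$, while $\hbir(f_\alpha)=0$ and $\hbir(f_{\alpha'})=\log\lambda$.
\end{cornn}

The conjecture also fails on projective spaces, starting in dimension two.

\begin{thmB}
\begin{enumerate}[{\rm (i)}]
\item The rational self-map
\[
 f(w,x)=\Big(w+1,\ x^2+\frac1{wx^2}\Big)
\]
of $\PP^2$ satisfies $\halg(f)=\log4$ and $\hbir(f)=\log2$.
\item The birational self-map
\[
 f(w,x,y)=\Big(w+1,\ y,\ \frac1x\Big(y^9+\frac1{wy^9}\Big)\Big)
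\]
of $\PP^3$ satisfies $\halg(f)\ge\log17$ and $\hbir(f)\le\log10$.
\end{enumerate}
Both statements persist for the product of $f$ with the identity of $\PP^j$, $j\ge1$.
\end{thmB}

The factor $\frac12$ in part (i) is sharp among maps of this shape.

\begin{thmC}
Let $f(w,x)=(\tau(w),g(w,x))$ be a dominant rational self-map of $\PP^1\times\PP^1$, where $\tau$ is a M\"obius transformation. Then $\hbir(f)\ge\frac12\halg(f)$.
\end{thmC}

Equality in \eqref{DSbound} has mostly been studied for maps with one dynamical degree strictly larger than the others, for which it was conjectured in \cite{Guedj}. We refer to \cite{GuedjAnn,Dujardin,DDG,DTV}, and to \cite{DR,LZ} for recent work on measures of maximal entropy. Our examples are not of this kind, and they have no bearing on that conjecture. We do not know whether the phenomenon of Theorem~A occurs on a rational variety, or whether Theorem~C holds for all surface maps.

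The strategy of proof has a parallel in the work of Einsiedler, Kadyrov and Pohl \cite{EKP} on diagonal flows in rank one. They count separately the orbit segments that run high in a cusp, and find that escaping mass carries at most half of the maximal entropy. They conclude that high entropy prevents total escape of mass. Our argument runs in the opposite direction. Our phase space is the inverse limit of all models, and the cusp is the part of it where some coordinate is $0$ or $\infty$. In Section~\ref{sec_count} we count orbit segments in the cusp. There a rational function typically sees which of its monomials is largest, but not the arguments of the coordinates, and the count is correspondingly small. We then arrange for \emph{all} mass to escape. In Theorem~B the translation $w\mapsto w+1$ does this. In Theorem~A the cause is a rotation in the logarithms of the coordinates, driven by the unbounded function $\log|c|$.

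Several ideas are borrowed. Escape along $w\mapsto w+1$ is the mechanism of Guedj's example. Favre and Rivera-Letelier \cite{FRL} found that a rational map over a non-archimedean field can act as a tent map on a segment and have entropy smaller than the logarithm of its degree. This lies behind Theorem~B, and Lemma~\ref{folding} adapts their lower bound for the entropy. Entropy on spaces of valuations is studied in \cite{FTX}, and the twisted maps of Section~\ref{sec_half} in \cite{Birkett}. The isometric extensions of Section~\ref{sec_escape} are the cylindrical vortices of \cite{CNP}, here with logarithmic singularities. Over circle rotations, such singularities are a familiar obstruction to solving cohomological equations, see \cite{FL}.

\section{The space of places}\label{sec_places}

Fix a countable algebraically closed field $F\subset\CC$ over which $X$ and $f$ are defined, and let $L=F(X)$. A \emph{place} $\xi$ assigns to each $\varphi\in L$ a value $\varphi(\xi)\in\PP^1(\CC)$ in such a way that the functions with finite value form a valuation ring containing $F$, on which $\xi$ is a homomorphism of $F$-algebras. We write $v_\xi$ for the associated valuation. Thus $v_\xi(\varphi)>0$ if and only if $\varphi(\xi)=0$.

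A place has a \emph{center} in $Y(\CC)$ for each model $Y$ defined over $F$. The centers identify the set $\pl$ of all places with the inverse limit of these countably many spaces $Y(\CC)$. So $\pl$ is compact and metrizable, and its topology is that of pointwise convergence on $L$. We call a point of an irreducible $F$-variety \emph{generic} if it lies on no proper $F$-subvariety. The generic points of $X$ correspond to the places with trivial valuation, and they are dense in $\pl$. The map $f$ acts continuously on $\pl$ by
\[
 \varphi(f\xi)=(f^*\varphi)(\xi),\qquad v_{f\xi}(\varphi)=v_\xi(f^*\varphi).
\]

\begin{lemma}\label{variational}
The entropy of $f$ on $\pl$ is the supremum of $\htop(f_Y)$ over the models $Y$ defined over $F$. Hence $\hbir(f)$ is the supremum of $h_\mu(f)$ over all choices of $F$ and all ergodic probability measures $\mu$ on $\pl$.
\end{lemma}

\begin{proof}
Send $\xi$ to the sequence of centers of $f^n\xi$ in $Y$. The image of this continuous map $\pl\to Y^\N$ is the closure of the set of generic orbits. Every orbit which avoids the indeterminacy set is a limit of generic orbits, so the shift on the image has entropy $\htop(f_Y)$. The system $(\pl,f)$ is the inverse limit of these factors, which gives the first claim. The second follows from the variational principle, since every model is defined over some $F$.
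\end{proof}

We compute algebraic entropies with the product formula \cite{DN}. We only need the following case. If $f$ preserves a fibration and all dynamical degrees of the map on the base equal $1$, then $\halg(f)$ is the largest exponential growth rate of the degrees of $f^n$ restricted to a generic fiber.

\begin{lemma}\label{product}
Neither $\halg$ nor $\hbir$ changes when $f$ is replaced by $f\times\id_{\PP^1}$.
\end{lemma}

\begin{proof}
For $\halg$ this is the product formula. Let $\pl'$ be the space of places of $L(y)$. It has $\pl$ as a factor, and by Bowen's inequality \cite[Theorem~17]{Bowen} it suffices to show that the fiber over any $\xi\in\pl$ has entropy zero.

Fix $\varphi_1=y,\varphi_2,\dots,\varphi_r\in L(y)$. For generic $x\in X$, the map
\[
 y\mapsto\big(\varphi_i(f^jx,y)\big)_{i\le r,\ j<n}
\]
parametrizes a curve of area $O(n)$ in $(\PP^1)^{rn}$. This gives a rational map from $X$ to a Chow variety, which extends continuously to $\pl$. As generic points are dense in $\pl'$, the same functions send the fiber over $\xi$ into a curve of area $O(n)$. By Lelong's inequality, an $\eps$-ball centered on a curve contains a part of it whose area is bounded below in terms of $\eps$ alone (see \cite{Gromov}). So the curve contains only $O_\eps(n)$ points that are $\eps$-separated.
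\end{proof}

\section{Counting orbits in the cusp}\label{sec_count}

All our counts rest on the elementary fact that $n$ linear forms on $\R^N$ take $O(n^N)$ different patterns of signs, with a constant depending only on $N$.

Suppose that $L=F(B)(x_1,\dots,x_r)$, where $B$ is a projective manifold (possibly a point), and that $f$ covers an automorphism $\tau$ of $B$. For $m\in\Z^r$ we write $x^m=x_1^{m_1}\cdots x_r^{m_r}$, and we set
\[
 \Lambda(\xi):=\{m\in\Z^r\mid v_\xi(x^m)=0\}.
\]
This is a subgroup of $\Z^r$ with torsion-free quotient. It records the monomials whose arguments can be observed at $\xi$. The \emph{cusp} is the set of places with $\Lambda(\xi)\ne\Z^r$. We begin with its deepest part.

\begin{prop}\label{deep}
Let $\mu$ be an invariant probability measure on $\pl$, and let $\xi\mapsto A(\xi)$ be a Borel map into a set of $s$ integer $r\times r$ matrices. Suppose that almost every $\xi$ lies over a generic point of $B$ and satisfies $\Lambda(\xi)=0$ and
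\begin{equation}\label{monomial}
 v_{f\xi}(x^m)=v_\xi(x^{A(\xi)m})\quad\text{for all $m\in\Z^r$.}
\end{equation}
Then $h_\mu(f)\le\htop(\tau)+\log s$.
\end{prop}

\begin{proof}
Let $\xi$ lie over a generic point $b$ and satisfy $\Lambda(\xi)=0$. Then $v_\xi$ is trivial on $F(B)$, and distinct monomials have distinct valuations. Every nonzero polynomial over $F(B)$ therefore has a unique term of least valuation, and a quotient of two polynomials has the same value at $\xi$ as the quotient of these terms. So $\xi$ is determined by $b$ and the signs of all $v_\xi(x^m)$.

For a finite set $S\subset\Z^r\smallsetminus\{0\}$, let $\mathcal P_S$ be the partition by the signs of $v_\xi(x^m)$, $m\in S$. By the above, these partitions and those pulled back from $B$ generate the Borel $\sigma$-algebra modulo $\mu$. It remains to show that $h_\mu(f,\mathcal P_S)\le\log s$.

Fix one of the $s^n$ possible words $A(\xi),\dots,A(f^{n-1}\xi)$. By \eqref{monomial}, the element of $\bigvee_{j<n}f^{-j}\mathcal P_S$ containing $\xi$ is given by the signs of $v_\xi(x^m)$ for a fixed list of $n|S|$ vectors $m$. Replace each $m$ by $\pm m$ so that its valuation is positive. The convex hull of the resulting integer vectors does not contain $0$, so some real linear form is positive on all of them. Thus every pattern which occurs is realized by a real linear form, and there are $O(n^r)$ patterns. Altogether $O(n^rs^n)$ elements have positive measure.
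\end{proof}

The next lemma says that no entropy is hidden above a fixed point at which $f$ is locally invertible.

\begin{lemma}\label{fixedpoint}
Let $Y$ be a model over $F$ and $p\in Y(F)$ a smooth point. Suppose that $f_Y$ is holomorphic at $p$, fixes $p$ and has invertible derivative there. Then $h_\mu(f)=0$ for every ergodic measure $\mu$ carried by the places with center $p$.
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the direct limit of the local ring of $p$ over $F$ under iteration of $f^*$, and let $\mm$ be its maximal ideal. The transition maps are flat and unramified, so $\mathcal O$ is Noetherian \cite[$0_{\mathrm{III}}$, 10.3.1.3]{EGA}. It is countable with residue field $F$, and $f^*$ is an automorphism of it. The natural extension of $\mu$ has the same entropy as $\mu$. It lives on the places $\xi$ of the fraction field of $\mathcal O$ with $v_\xi\ge0$ on $\mathcal O$ and $v_\xi>0$ on $\mm$. We work with this extension.

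Since $\mathcal O$ is Noetherian and $v_\xi$ has rank at most $k$, the set $v_\xi(\mathcal O\smallsetminus\{0\})$ is well ordered, of order type at most that of the lexicographic order on $\N^k$ \cite[Appendix~3]{ZS}. Let $o(P,\xi)$ be the ordinal giving the position of $v_\xi(P)$ in this set. By transfinite induction it is a Borel function of $\xi$, and $o(P,f\xi)=o(f^*P,\xi)$. Hence the countably many ideals
\[
 I_\beta(\xi):=\{P\mid o(P,\xi)\ge\beta\}\cup\{0\}
\]
satisfy $I_\beta(f\xi)=(f^*)^{-1}I_\beta(\xi)$. The function $\xi\mapsto I_\beta(\xi)+\mm^N$ takes countably many values, and its value at $\xi$ determines its value at $f\xi$. So it defines a periodic factor. By Krull's intersection theorem these functions, for all $\beta$ and $N$, determine $v_\xi$. Therefore the factor $\xi\mapsto v_\xi$ has entropy zero.

Since $F$ is dense in $\CC$, two places with the same valuation are separated by one of the countably many sets
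\[
 G=\{\xi\mid o(P,\xi)=o(Q,\xi)=\beta,\ |(P/Q)(\xi)|<1\}.
\]
It suffices to show that each partition $\{G,G^c\}$ has entropy zero relative to this factor. The $F$-vector space $V=I_\beta(\xi)/I_{\beta+1}(\xi)$ has finite dimension $D$, which is constant almost everywhere by ergodicity. There is an $F$-linear map $l_\xi\colon V\to\CC$ such that $(P'/Q')(\xi)=l_\xi(P')/l_\xi(Q')$ whenever $o(P',\xi)=o(Q',\xi)=\beta$.

Now fix the valuation. This fixes $V$, and it fixes the set of times $j<n$ at which both $(f^j)^*P$ and $(f^j)^*Q$ have ordinal $\beta$. At these times, $f^j\xi\in G$ means
\[
 |l_\xi((f^j)^*P)|^2<|l_\xi((f^j)^*Q)|^2,
\]
and at the other times $f^j\xi\notin G$. These inequalities are linear in the Hermitian form $|l_\xi|^2$, so there are $O(n^{D^2})$ itineraries of length $n$.
\end{proof}

For Theorem~B we need an estimate on the whole cusp. Let $B$ be a point and $r\in\{2,3\}$, and write $t=x_1$. Suppose that $f^*t=t/(1+t)$ and that $f^*x_2,\dots,f^*x_r$ are Laurent polynomials. We call $\xi$ \emph{nondegenerate} if $v_\xi(t)>0$ and each of these Laurent polynomials has a unique term of least valuation. Then \eqref{monomial} holds, where $A(\xi)e_1=e_1$ and, for $i\ge2$, $A(\xi)e_i$ is the exponent of that term of $f^*x_i$. Let $\bar A(\xi)$ be the induced endomorphism of $\Z^r/\Z e_1$.

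\begin{prop}\label{wholecusp}
Let $\mu$ be an ergodic measure carried by the nondegenerate places. Suppose that $A(\xi)$ takes at most $s$ values, all of nonzero determinant, and of determinant $\pm1$ if $r=3$. Suppose further that every product of $n\ge1$ of the matrices $\bar A(\xi)$ has spectral radius at most $R^n$ and no eigenvalue of modulus one. Then
\[
 h_\mu(f)\le\log\max(s,R).
\]
\end{prop}

\begin{proof}
We have $\Lambda(\xi)\cap\Z e_1=0$, and $\Lambda(f\xi)$ is the preimage of $\Lambda(\xi)$ under $A(\xi)$. So the rank of $\Lambda(\xi)$ is less than $r$ and is constant almost everywhere. If it is zero, Proposition~\ref{deep} applies.

Suppose that $r=3$ and the rank is one. As $\Z^3$ has countably many subgroups, almost every $\xi$ satisfies $\Lambda(f^n\xi)=\Lambda(\xi)$ for some $n\ge1$. A product of the matrices $\bar A$ then has the eigenvalue $\pm1$, contrary to the hypothesis.

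It remains to treat rank $r-1$. Here $v_\xi(x^m)=\langle\nu,m\rangle\gamma$ with $\gamma>0$ and a primitive vector $\nu=\nu(\xi)\in\Z^r$ with $\nu_1>0$. The matrix $A=A(\xi)$ depends only on $\nu$, and the vector $\nu'=\nu(f\xi)$ is determined by $A^{\mathsf T}\nu=j\nu'$ for an integer $j\ge1$. By ergodicity $\nu$ runs through a single periodic orbit. Since $\nu_1=j\nu_1'$, we have $j=1$ along this orbit.

Choose a basis of $\Z^r$ consisting of a vector $m$ with $\langle\nu,m\rangle=1$ and a basis of $\Lambda(\xi)$. The corresponding monomials $z,u_1,\dots,u_{r-1}$ are coordinates on an open subset $\CC\times(\CC^*)^{r-1}$ of a model, and the center of $\xi$ lies on the divisor $D_\nu=\{z=0\}$ in this subset. Each $f^*(x^m)/x^{Am}$ is holomorphic near $D_\nu$ and equals a nonzero constant on $D_\nu$. Since $j=1$ and $\det A\ne0$, it follows that $f$ is a local biholomorphism at each point of $D_\nu$ and maps $D_\nu$ to $D_{\nu'}$ by a monomial map followed by a translation.

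Let $Z(\xi)$ be the smallest $F$-subvariety of $D_{\nu(\xi)}$ which contains the center of $\xi$. It takes countably many values and $Z(f\xi)=f(Z(\xi))$, so the pair $(\nu,Z)$ is periodic, say of period $n$. Let $\mu'$ be $\mu$ conditioned on one value of this pair. Then $\mu'$ is ergodic for $f^n$ and $h_{\mu'}(f^n)=nh_\mu(f)$. The exponent matrix $M$ of $f^n|_{D_\nu}$ has the same eigenvalues as a product of $n$ of the matrices $\bar A$. There are three possibilities for $Z$.

If $Z$ is a point, then $h_{\mu'}(f^n)=0$ by Lemma~\ref{fixedpoint}.

If $r=3$ and $Z$ is a curve, consider the nonzero vectors $(\ord_pu_1,\ord_pu_2)$, where $p$ runs through the smooth completion of $Z$. They form a finite nonempty set which is permuted by $M$. This is impossible, as no eigenvalue of $M$ has modulus one.

If $Z=D_\nu$, then the valuation ring of $\xi$ is the local ring of the divisor $D_\nu$, and $\xi$ is determined by its center. So $\mu'$ is isomorphic to an invariant measure on $D_\nu=(\CC^*)^{r-1}$. The vector $(\log|u_i|)_i$ evolves under a hyperbolic affine map, hence equals the fixed point of this map almost surely. On the corresponding compact torus, $f^n$ is affine with linear part $M$. At most one eigenvalue of $M$ lies outside the unit circle, so the entropy is at most $n\log R$.
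\end{proof}

\section{Escape of mass along a rotation}\label{sec_escape}

Let $E$ and $c$ be as in the introduction, and let $\|\cdot\|$ denote the distance to $0$ in $E$. Recall that $\alpha\in E$ is \emph{singular} if $\sqrt N\min_{1\le j\le N}\|j\alpha\|\to0$ as $N\to\infty$. If the multiples of $\alpha$ are not dense, this minimum is $O(1/N)$ and $\alpha$ is singular. We consider two base systems:
\begin{enumerate}[(a)]
\item $B=E$ and $\tau(b)=b+\alpha$, where $\alpha$ is not singular;
\item $B=E^2$ and $\tau(b_1,b_2)=(b_1+\alpha,b_2+b_1)$, where the multiples of $\alpha$ are dense in $E$.
\end{enumerate}
In both cases $\tau$ is affine and unipotent, so $\htop(\tau)=0$ and all its dynamical degrees are $1$. By Weyl's equidistribution theorem, the Haar measure is the only invariant probability measure.

Let $z_j(b)\in E$ be the last coordinate of $\tau^jb$, and let $\phi=\log|c|$. The function $c$ has a double pole at $0$ and a double zero at $\frac{1+i}2$. We write $\Sigma$ for the set of these two points.

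\begin{prop}\label{escape}
Let $|\eta|=1$. In both cases, the map
\[
 B\times\CC\to B\times\CC,\qquad(b,\zeta)\mapsto\big(\tau b,\ \eta\zeta+\phi(z_0(b))\big),
\]
defined for $z_0(b)\notin\Sigma$, has no invariant probability measure.
\end{prop}

\begin{proof}
Suppose that there is one. It projects to the Haar measure on $B$. Let $\mu_b$ be its conditional measures on the fibers, and let $u(b)\in\CC$ be the unique minimum point of the proper, strictly convex function
\[
 y\mapsto\int\Big(\sqrt{1+|y-\zeta|^2}-\sqrt{1+|\zeta|^2}\Big)\,d\mu_b(\zeta).
\]
The function $u$ is measurable, and its construction commutes with isometries of $\CC$. Hence $u\circ\tau=\eta u+\phi(z_0)$ almost everywhere, and
\[
 u\circ\tau^N-\eta^Nu=\sum_{j<N}\eta^{N-1-j}\phi(z_j).
\]
For small $h>0$ let $\Delta_h$ be the difference operator with step $h$ in the last coordinate. It commutes with composition by $\tau$. With $\psi_h=\Delta_h^3\phi$ we obtain
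\begin{equation}\label{differences}
 (\Delta_h^3u)\circ\tau^N-\eta^N\Delta_h^3u=\sum_{j<N}\eta^{N-1-j}\psi_h(z_j).
\end{equation}
Since $u$ is measurable, the left hand side tends to $0$ in measure as $h\to0$, uniformly in $N$. We show that the right hand side does not.

Near a point $p\in\Sigma$, the function $\phi$ is the sum of $\pm2\log|z-p|$ and a smooth function. So, with an absolute constant $C$,
\begin{align}
 |\psi_h(z)|&\le Ch^3\dist(z,\Sigma)^{-3}&&\text{if $\dist(z,\Sigma)\ge6h$},\label{far}\\
 |\psi_h(z)|&\ge2\log(h/\|z\|)-C&&\text{if $\|z\|\le h/2$},\label{near}\\
 \textstyle\int_E|\psi_h|&\le Ch^2.\label{mean}
\end{align}
We claim that there are $\kappa,C_1>0$ and arbitrarily large $N$ with the following property for $h=\kappa N^{-1/2}$. For all $j<N$ and $0<\delta\le\frac12$, the mean of
\[
 R_j:=\sum_{i<N,\ i\ne j}|\psi_h(z_i)|
\]
over the set $\{\|z_j\|\le\delta h\}$ is at most $C_1$.

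In case (a), choose $\kappa$ and arbitrarily large $N$ such that $\|l\alpha\|\ge20h$ for $1\le l\le2N$. The points $z_i=z_j+(i-j)\alpha$ are then $20h$-separated. Since $\Sigma$ consists of $2$-torsion points, $\|z_j\|\le h/2$ implies $\dist(z_i,\Sigma)\ge6h$ for $i\ne j$. Summing \eqref{far} over this separated set bounds $R_j$ by a constant.

In case (b) we take $\kappa=1$. We have $z_j=b_2+jb_1+\binom j2\alpha$, so $z_i$ and $z_j$ are independent and uniformly distributed for $i\ne j$. By \eqref{mean}, the mean in question is at most $CNh^2=C$. This proves the claim.

By \eqref{near} we can fix $\delta$, independently of $h$, such that $|\psi_h(z)|\ge2C_1+1$ for $\|z\|\le\delta h$. The sets
\[
 G_j=\{\|z_j\|\le\delta h,\ R_j\le2C_1\},\qquad j<N,
\]
are then pairwise disjoint, and each has measure at least $\frac12\pi\delta^2h^2$ by Markov's inequality. On their union, which has measure at least $\frac12\pi\delta^2\kappa^2$, the right hand side of \eqref{differences} has modulus at least $1$. This is a contradiction.
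\end{proof}

\section{Vanishing of entropy and proof of Theorem~A}\label{sec_A}

Let $(B,\tau)$ be one of the systems (a), (b), and consider the birational map
\[
 f(b,x_1,x_2,x_3,x_4)=\Big(\tau b,\ x_2,\ x_3,\ x_4,\ c(z_0(b))\,\frac{x_2x_3x_4}{x_1}\Big)
\]
of $B\times(\PP^1)^4$. The vector $\ell=(\log|x_i|)_i\in\R^4$ evolves by
\begin{equation}\label{logs}
 \ell\mapsto M\ell+\phi(z_0(b))e_4,\qquad
 M\ell=(\ell_2,\ \ell_3,\ \ell_4,\ -\ell_1+\ell_2+\ell_3+\ell_4).
\end{equation}

\begin{lemma}\label{salem}
The eigenvalues of $M$ are $\lambda,\lambda^{-1},\eta,\bar\eta$ with $|\eta|=1$. No power $M^n$, $n\ge1$, preserves a proper nonzero rational subspace. The same holds for $M^{\mathsf T}$.
\end{lemma}

\begin{proof}
The characteristic polynomial is $T^4-T^3-T^2-T+1$, whose roots satisfy $T+T^{-1}=(1\pm\sqrt{13})/2$. This gives the first claim. The polynomial is irreducible, because it has no rational root and $\eta+\bar\eta$ is irrational. So $\eta$ is conjugate to $\lambda$ and is not a root of unity. The four conjugates $\lambda^{\pm n},\eta^{\pm n}$ of $\lambda^n$ are therefore distinct, and the characteristic polynomial of $M^n$ is irreducible.
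\end{proof}

On a generic fiber, $f^n$ is the monomial map with matrix $M^n$ followed by a translation of the torus. The $p$-th dynamical degree of a monomial map is the product of the $p$ largest moduli of its eigenvalues \cite{FW,Lin}. Hence $\halg(f)=\log\lambda$ by the product formula.

The next inequality is our counterpart of the main estimate of \cite{EKP}. Here the mass in the cusp contributes nothing. Let $\pl^\circ=\{\xi\mid\Lambda(\xi)=\Z^4\}$ be the complement of the cusp.

\begin{prop}\label{entropymass}
Every invariant probability measure $\mu$ on $\pl$ satisfies
\[
 h_\mu(f)\le\mu(\pl^\circ)\log\lambda.
\]
\end{prop}

\begin{proof}
We may assume that $\mu$ is ergodic. It projects to the Haar measure on $B$, so almost every $\xi$ lies over a generic point. There $c(z_0)$ has valuation zero, and \eqref{monomial} holds with the constant matrix $A=M^{\mathsf T}$. Thus $\Lambda(f\xi)=A^{-1}\Lambda(\xi)$. As there are countably many subgroups of $\Z^4$, Poincar\'e recurrence shows that $\Lambda(\xi)$ is almost surely preserved by a power of $A$. By Lemma~\ref{salem} and ergodicity, either $\Lambda=0$ almost everywhere or $\Lambda=\Z^4$ almost everywhere. In the first case Proposition~\ref{deep} with $s=1$ gives $h_\mu(f)=0$. In the second case $\mu(\pl^\circ)=1$, and we use Lemma~\ref{variational} and \eqref{DSbound}.
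\end{proof}

\begin{proof}[Proof of Theorem~A]
Let $l\colon\R^4\to\CC$ be a nonzero linear map with $l\circ M=\eta l$. The vectors $M^je_4$ span $\R^4$ by Lemma~\ref{salem}, so we may normalize $l(e_4)=1$. Let $\mu$ be ergodic. If $\mu(\pl^\circ)>0$, then $\mu(\pl^\circ)=1$ as above, and the coordinates $x_i(\xi)$ lie in $\CC^*$ almost surely. By \eqref{logs}, the image of $\mu$ under $\xi\mapsto(b,l(\ell))$ is invariant under the map of Proposition~\ref{escape}, which is impossible. So $\mu(\pl^\circ)=0$, and $h_\mu(f)=0$ by Proposition~\ref{entropymass}. Lemma~\ref{variational} gives $\hbir(f)=0$.

Case (a) yields the examples in dimension five. For an example over a number field we use case (b). The curve $E$ is isomorphic to $y^2=c^3-c$, and the circle $\R/\Z$ corresponds to the real points with $c\ge1$. Let $\alpha_1,\alpha_2\in\R/\Z$ correspond to $(2,\sqrt6)$ and $(9,12\sqrt5)$. These points come from rational points with $y\ne0$ on the curves $y^2=x^3-n^2x$ for $n=6$ and $n=5$, so they have infinite order. They are independent over $\Z$, because a Galois automorphism negates one and fixes the other. Hence the multiples of $\alpha=\alpha_1+i\alpha_2$ are dense in $E$. This point is algebraic, since multiplication by $i$ is defined over $\Q(i)$. So $f$ is defined over a number field.

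Lemma~\ref{product} provides the examples in all higher dimensions.
\end{proof}

\begin{proof}[Proof of the Corollary]
For almost every $\alpha'\in\R/\Z$ there is $\kappa>0$ with $|e^{2\pi in\alpha'}-\eta|\ge\kappa n^{-2}$ for all $n\ne0$. Choose such an $\alpha'$ and a nonsingular $\alpha$, both outside $E(\overline\Q)$. Some automorphism of $\CC$ over $\overline\Q$ takes $\alpha$ to $\alpha'$, and so it takes the map $f_\alpha$ of \eqref{falpha} to $f_{\alpha'}$. We have seen that $\hbir(f_\alpha)=0$.

The circle $\{\operatorname{Im}b=\frac14\}$ is invariant under translation by $\alpha'$, and $\phi$ is real analytic on it. The norms of $(e^{2\pi in\alpha'}-M)^{-1}$ grow at most polynomially in $n\in\Z$. Fourier series therefore give a continuous solution $U$, with values in $\R^4$, of
\[
 U(b+\alpha')=MU(b)+\phi(b)e_4
\]
on this circle. The set $\{\operatorname{Im}b=\frac14,\ \ell=U(b)\}$ is compact and invariant, and $f_{\alpha'}$ is holomorphic near it. Its fibers are real $4$-tori, on which $f_{\alpha'}$ acts by affine maps with linear part $M$. Thus $\htop(f_{\alpha'})\ge\log\lambda=\halg(f_{\alpha'})$.
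\end{proof}

\section{Maps of projective space and proof of Theorem~B}\label{sec_B}

We use the coordinate $t=1/w$, so that $f^*t=t/(1+t)$. The only invariant probability measure of this M\"obius transformation is the point mass at $0$. So for any ergodic measure $\mu$ on $\pl$, almost every $\xi$ satisfies
\[
 \theta:=v_\xi(t)>0,
\]
and $v_{f^n\xi}(t)=\theta$ for all $n$. In other words, all mass lies in the cusp. To apply Proposition~\ref{wholecusp} we show that an orbit contains only finitely many degenerate places. These places then form a null set by Poincar\'e recurrence. We compute in the value group of $\xi$ tensored with $\Q$.

\begin{proof}[Proof of Theorem~B]
(i) The map on the fibers has degree four, so $\halg(f)=\log4$. We have $f^*x=x^2+tx^{-2}$. Let $a_n=v_{f^n\xi}(x)$. The place $f^n\xi$ is degenerate if and only if $a_n=\theta/4$, and otherwise
\[
 a_{n+1}=\min(2a_n,\ \theta-2a_n).
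\]
If $a_n=\theta/4$, then $a_{n+1}\ge\theta/2$, and so $a_j\le0$ for all $j\ge n+2$. Hence an orbit is degenerate at most once. There are two matrices $A(\xi)$, and $\bar A(\xi)=\pm2$. Proposition~\ref{wholecusp} with $s=R=2$ and Lemma~\ref{variational} give $\hbir(f)\le\log2$. Equality holds because on $\PP^1\times\PP^1$ the map $f$ is holomorphic near the circle $\{t=0,\ |x|=1\}$ and acts on it by $x\mapsto x^2$.

(ii) Write the last two components of $f^n$, $n\in\Z$, as $(y_n,y_{n+1})$. Then
\[
 y_{n+1}y_{n-1}=y_n^9+\frac1{(w+n-1)y_n^9}.
\]
Let $\delta_n$ be the degree of $y_n$ as a rational function of $y$. We have $\delta_0=0$, $\delta_1=1$ and $\delta_{n+1}+\delta_{n-1}\ge18\delta_n$. By induction $\delta_{n+1}\ge17\delta_n$, so $d_1(f)\ge17$.

Let $a_n=v_\xi(y_n)$. Degeneracy occurs when $a_n=\theta/18$, and then $a_{n+1}+a_{n-1}\ge\theta/2$. Otherwise
\[
 a_{n+1}+a_{n-1}=\min(9a_n,\ \theta-9a_n).
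\]
If $|a_n|\ge\max(|a_{n-1}|,\theta/4)$, it follows that
\[
 |a_{n+1}|\ge9|a_n|-\theta-|a_{n-1}|\ge4|a_n|,
\]
and $|a_j|$ increases for all $j\ge n$. The same holds with time reversed. If $a_n=\theta/18$, then one of $a_{n\pm1}$ is at least $\theta/4$, so $n$ is the last or the first index with this value. Hence an orbit is degenerate at most twice.

There are two matrices $A(\xi)$, and the transposes of $\bar A(\xi)$ are
\[
 \begin{pmatrix}0&1\\-1&\pm9\end{pmatrix}.
\]
They have determinant $1$ and operator norm $10$ for the maximum norm. They preserve the cone $\{(p_1,p_2)\mid|p_2|\ge|p_1|\}$ and expand its vectors by a factor of at least $8$. So a product of $n$ of them has spectral radius between $8^n$ and $10^n$, and has no eigenvalue of modulus one. Proposition~\ref{wholecusp} with $s=2$ and $R=10$ gives $\hbir(f)\le\log10$.

The statement about products follows from Lemma~\ref{product}.
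\end{proof}

\section{Sharpness of the factor one half}\label{sec_half}

In this section we prove Theorem~C. Choose a coordinate $t$ on the base with $\tau(0)=0$, and let $d$ be the degree of $g$ in $x$. Then $\halg(f)=\log d$, and we may assume $d\ge2$. We will write $\log d$ as a sum of two terms, each at most $\hbir(f)$. For the Berkovich line we refer to \cite{BR,FRL}.

Let $K_q=F((t^{1/q}))$, and let $K$ be the completion of the union of these fields. It is algebraically closed and separable as a metric space, so the Berkovich projective line $\BB$ over $K$ is compact and metrizable. Extend $t\mapsto\tau(t)$ to an isometric automorphism $\sigma$ of $K$ over $F$, with $\sigma(t^{1/q})\in t^{1/q}F[[t]]$. This extends $f^*$ to $K(x)$, and defines a continuous map
\[
 \Phi\colon\BB\to\BB,\qquad|\varphi|_{\Phi\zeta}=|f^*\varphi|_\zeta.
\]
It is the composition of the rational map $g$ with the homeomorphism induced by $\sigma$. We write $\deg_\zeta\Phi$ for the local degree of $g$ at $\zeta$. Local degrees multiply along orbits and sum to $d$ over each fiber.

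The homeomorphism induced by $\sigma$ fixes the Gauss point and preserves the tree metric, so the usual construction of the equilibrium measure applies. Namely, if $\mu_0$ is the point mass at the Gauss point, then $\Phi^*\mu_0=d\mu_0+\Delta u$ with $u$ continuous, and we set
\[
 \mu=\lim_{n\to\infty}d^{-n}(\Phi^n)^*\mu_0=\mu_0+\Delta\sum_{n\ge0}d^{-n-1}u\circ\Phi^n.
\]
This probability measure satisfies $\Phi^*\mu=d\mu$. So it is invariant, and its conditional measure on a fiber of $\Phi$ gives the mass $d^{-1}\deg_\zeta\Phi$ to $\zeta$. Since its potential is continuous, it has no atoms in $\PP^1(K)$. Let
\[
 \chi:=\int\log\deg_\zeta\Phi\,d\mu(\zeta).
\]

\begin{lemma}\label{folding}
We have $\hbir(f)\ge\log d-\chi$.
\end{lemma}

\begin{proof}
The Galois group $G\cong\widehat\Z$ of $K_1$ acts on $\BB$ and commutes with $\Phi$. The quotient $\BB/G$ is the Berkovich line over $K_1$. It is a factor of the compact invariant set $\{\xi\in\pl\mid t(\xi)=0\}$, by the map
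\[
 |\varphi|=|t|^{\sup\{a\in\Q\,\mid\,v_\xi(\varphi)\ge av_\xi(t)\}}.
\]
Indeed, this map is continuous and equivariant, and its image contains the dense set of points of type~II. By Lemma~\ref{variational} it suffices to bound the entropy of the image $\bar\mu$ of $\mu$ in $\BB/G$.

The stabilizer of $\zeta$ in $G$ is contained in that of $\Phi\zeta$. A closed subgroup of $\widehat\Z$ is determined by which of the countably many subgroups $p^j\Z_p$ it contains. The fixed set of each of these is forward invariant under $\Phi$, so it differs from its preimage by a null set. Hence the two stabilizers agree almost everywhere. It follows that $\BB\to\BB/G$ is injective on almost every fiber of $\Phi$, and the conditional measures of $\bar\mu$ on fibers have the same weights as those of $\mu$. The entropy of an endomorphism is at least the mean entropy of these conditional measures, which is $\log d-\chi$.
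\end{proof}

\begin{lemma}\label{residual}
If $\zeta$ is a point of type~II with $\Phi^n\zeta=\zeta$, then $\log\deg_\zeta\Phi^n\le n\hbir(f)$.
\end{lemma}

\begin{proof}
The residue field of $K(x)$ at $\zeta$ is a rational function field $F(y)$, on which $(f^n)^*$ induces an endomorphism of degree $m=\deg_\zeta\Phi^n$. The residue field of $L=F(t,x)$ at $\zeta$ is an invariant subfield over which $F(y)$ is finite, so the induced endomorphism of this subfield also has degree $m$. It corresponds to a self-map of degree $m$ of a smooth projective curve $\Gamma$, and this self-map has entropy $\log m$. Composing the residue map of $L$ with evaluation at the points of $\Gamma(\CC)$ embeds $\Gamma(\CC)$ continuously and $f^n$-equivariantly in $\pl$. Now apply Lemma~\ref{variational}.
\end{proof}

\begin{lemma}\label{closing}
We have $\hbir(f)\ge\chi$.
\end{lemma}

\begin{proof}
Choose $q$ such that the critical values of $g$ lie in $\PP^1(K_q)$. Let $S$ be the set of $\zeta\in\BB$ with $|\varphi|_\zeta\in|K_q|\cup\{\infty\}$ for all $\varphi\in K_q(x)$. Since $f^*$ preserves $K_q(x)$, we have $\Phi(S)\subseteq S$. The field $K_q$ is complete and discretely valued, and it has the same residue field as $K$. So $S$ consists of $\PP^1(K_q)$ and the countably many \emph{vertices} given by discs with center in $K_q$ and radius in $|K_q^*|$. The components of $\BB\smallsetminus S$ are the countably many open annuli
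\[
 \{|t|^{(j+1)/q}<|x-a|<|t|^{j/q}\},\qquad a\in K_q,\ j\in\Z.
\]
The critical values of all iterates of $\Phi$ lie in $\PP^1(K_q)$, and so outside these annuli. In residue characteristic zero, a connected finite \'etale cover of an open annulus is an annulus mapped by $z\mapsto z^m$ in suitable coordinates \cite[Section~6.3]{Berkovich}. Its local degree is $m$ on the skeleton and $1$ elsewhere.

We claim that if $\zeta$ and $\Phi^n\zeta$ lie on the skeleton of the same component $\mathcal A$, then
\begin{equation}\label{return}
 \log\deg_\zeta\Phi^n\le n\hbir(f).
\end{equation}
We may assume $m=\deg_\zeta\Phi^n>1$. The component $\mathcal A'$ of $\Phi^{-n}\mathcal A$ containing $\zeta$ is an annulus which covers $\mathcal A$ with degree $m$. It is disjoint from $S$, hence contained in $\mathcal A$. The two discs complementary to $\mathcal A$ lie in different components of $\BB\smallsetminus\mathcal A'$, since otherwise one such component would contain the skeleton of $\mathcal A$, and thus $\zeta$. So the skeleton of $\mathcal A'$ is a subinterval of that of $\mathcal A$. In the coordinate given by the logarithm of the radius to the base $|t|$, both intervals have rational endpoints, and $\Phi^n$ maps the smaller onto the larger affinely with slope $\pm m$. Hence the closure of the smaller interval contains a fixed point with rational coordinate, that is, of type~II. The local degree there is at least $m$, and \eqref{return} follows from Lemma~\ref{residual}. That lemma also gives \eqref{return} if $\zeta=\Phi^n\zeta$ is a vertex.

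By the ergodic theorem, $\chi(\zeta)=\lim\frac1n\log\deg_\zeta\Phi^n$ exists almost everywhere and has mean $\chi$. If $\chi(\zeta)>0$, the orbit of $\zeta$ meets a point of local degree greater than one. The image of this point is a critical value, a vertex or a point of a skeleton. The first possibility has probability zero. By Poincar\'e recurrence, almost every orbit which meets a given vertex or skeleton returns to it infinitely often. Applying \eqref{return} to these returns gives $\chi(\zeta)\le\hbir(f)$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Adding the inequalities of Lemmas~\ref{folding} and \ref{closing} gives $2\hbir(f)\ge\log d=\halg(f)$.
\end{proof}

\end{document}
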